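\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the compressible Euler limit of the Landau--Coulomb equation
for plane-symmetric data of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Landau equation with Coulomb interaction describes collisions in a plasma,
and its formal limit for small Knudsen number $\eps$ is the compressible Euler
system. This limit has been justified for solutions that stay close to a local
Maxwellian in strong norms. We prove it for plane-symmetric data that have only
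finite mass, energy and entropy. For all such data we construct a global
renormalized solution whose relative entropy with respect to a classical Euler
flow of any amplitude is bounded by a multiple of its initial value, up to an
error of order $\eps^{1/5}|\log\eps|$. No bound on higher moments, density or
temperature is assumed. The proof replaces the heat flux by the entropy flux
through material planes, which we control by the entropy production.
\end{abstract}

\section{Introduction}

The Landau equation is the basic kinetic model for Coulomb collisions. When
collisions are frequent, its solutions are expected to approach local
Maxwellians whose parameters solve the compressible Euler equations. For large
data the only known global solutions are the renormalized solutions with defect
measure of Villani \cite{Vil}, whose natural bounds are those on mass, energy
and entropy. Deriving the full Euler system from such bounds is a long-standing
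open problem for collisional kinetic equations; see \cite{SR}.

The known derivations are perturbative. For the Boltzmann equation they go back
to \cite{Nis,Caf}. For the Landau--Coulomb equation, Duan, Yang and Yu treated
smooth flows near a constant state \cite{DYY2} and planar rarefaction waves
\cite{DYY1}, and Lei, Liu, Xiao and Zhao justified the Hilbert expansion
\cite{LLXZ}. These works construct solutions near a local Maxwellian in weighted
Sobolev spaces. The relative entropy method \cite{Daf,Yau} allows rough data, and
it succeeds for kinetic models with a barotropic limit \cite{BV,CK}. With an
energy equation, however, it produces the heat flux, a cubic moment that the
entropy does not control. The recent result of Alves \cite{Alv} for the BGK
model accordingly assumes uniform bounds on a sixth moment, on the bulk
velocity, and on the temperature and its inverse.

In this work we prove the limit for the Landau--Coulomb equation without any
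hypothesis of this kind. If $\bar M$ is the local Maxwellian of the Euler flow
and $H$ is the relative entropy, we obtain
\begin{equation}\label{main}
 H\big(f(t)\,|\,\bar M(t)\big)\le
 C\Big(H\big(f_0\,|\,\bar M(0)\big)+\eps^{1/5}|\log\eps|\Big).
\end{equation}
The estimate holds for all regular solutions (Corollary~\ref{cor:reg}), and for a
global renormalized solution that we construct from $f_0$ and $\eps$ alone
(Theorem~\ref{thm:global}). The initial relative entropy may tend to zero
arbitrarily slowly, and $f_0$ may be unbounded, contain vacuum and have infinite
third moment. To our knowledge this is the first compressible Euler limit for
the Landau equation at this level of regularity. Our assumptions are:
\begin{enumerate}[(i)]
\item the data are plane-symmetric, with velocities in $\R^3$;
\item the boundary conditions are periodic;
\item the Euler solution is $C^2$, with positive density and temperature.
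\end{enumerate}

Like Feireisl and Novotn\'y \cite{FN} for fluids (see also \cite{BF}), we weight
the relative entropy by the reference temperature. This trades the heat flux for
the entropy flux, which is not controlled by the entropy either. We therefore
make the weight a function of the mass coordinate of the kinetic solution, so
that only the non-convective part of the entropy flux remains. Two new estimates
show that this part is small. The first is a functional inequality valid for all
densities. It uses the moment argument of Desvillettes \cite{Des}, refined near
equilibrium in \cite{CDH}, but needs no moment or entropy bound. The second
concerns large transverse velocities, where Coulomb collisions are weak. It uses
a localized form of the interaction functional of Bony \cite{Bon}, which
Cercignani \cite{Cer} applied to the Boltzmann equation.

Section~\ref{sec:eq} introduces the equations and states the assumptions. In
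Section~\ref{sec:rel} we prove a general version of \eqref{main} in which the
entropy flux appears as an error, and in Section~\ref{sec:est} we estimate this
error. Global solutions are constructed in Section~\ref{sec:global}, and
Section~\ref{sec:conc} discusses what remains open.

\section{The Landau equation and the Euler equations}\label{sec:eq}

\subsection{The kinetic equation}

Let $\T=\R/\mathbb Z$ and $0<\eps\le1/32$. We consider
\begin{equation}\label{landau}
 \partial_tf+v_1\partial_xf=\eps^{-1}Q(f),\qquad
 x\in\T,\quad v=(v_1,v_\perp)\in\R^3.
\end{equation}
For a pair of velocities $v,w$ we write
\[
 z=v-w,\quad \Pi=I-\frac{z\otimes z}{|z|^2},\quad F=f(v)f(w),\quad
 \xi=\nabla_v\log f,
\]
and a star denotes evaluation at $w$. The collision operator is
\[
 Q(f)=\operatorname{div}_v\int|z|^{-1}\Pi(\xi-\xi_*)F\,dw
 =a:D_v^2f+8\pi f^2,\qquad a=(|z|^{-1}\Pi)*f.
\]
It conserves mass, momentum and energy, and $\int Q(f)\log f\,dv=-D$, where
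\[
 D=\frac12\iint|z|^{-1}|\Pi(\xi-\xi_*)|^2F .
\]
Here and below $\iint$ is taken in $(v,w)$, and $\int_{t,x}$ is the integral over
$[0,T]\times\T$. We set $\vv=(1+|v|^2)^{1/2}$, $\rho=\int f\,dv$,
$\rho u=\int v_1f\,dv$ and $h=\int f\log f\,dv$. Two further quantities are
central:
\[
 B=\iint z_1^2F=2\rho\int(v_1-u)^2f\,dv,\qquad
 J=\rho\int(v_1-u)f\log f\,dv .
\]

We use $D$ through two inequalities. Symmetrizing and applying the
Cauchy--Schwarz inequality gives
\begin{equation}\label{weakQ}
 \Big|\int Q(f)\zeta\,dv\Big|^2\le
 D\iint|z|^{-1}|\nabla\zeta-\nabla\zeta_*|^2F .
\end{equation}
Next, let $e$ be a unit vector, let $\varphi(v,w)$ be smooth and of polynomial
growth, and let $\omega=\omega(|z|)$ be bounded with bounded support. Then
\begin{equation}\label{test}
 \Big|\iint\omega\Big(\Pi e\cdot(\nabla_v-\nabla_w)\varphi
 -4\varphi\frac{z\cdot e}{|z|^2}\Big)F\Big|^2
 \le 2D\iint|z|\,\omega^2\varphi^2F .
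\end{equation}
To see this, integrate $\omega\varphi\,\Pi e\cdot(\nabla_v-\nabla_w)F$ by parts
and use $(\nabla_v-\nabla_w)F=(\xi-\xi_*)F$. The factor $\omega$ is not
differentiated, because $\Pi e$ is tangent to the spheres $|z|=\text{const}$. For
$\varphi=z\cdot e$ the bracket in \eqref{test} equals $2-6(z\cdot e)^2/|z|^2$.

\begin{assumption}\label{ass:data}
The initial density $f_0\ge0$ is plane-symmetric, that is, it depends only on
$(x,v_1,|v_\perp|)$. It has total mass one, and
$f_0(|v|^2+|\log f_0|)$ is integrable.
\end{assumption}

\subsection{The Euler equations}

With $\bar D=\partial_t+\bar u\partial_x$ and $\bar p=\bar\rho\bar\theta$, the
limit system is
\begin{equation}\label{euler}
 \bar D\bar\rho=-\bar\rho\bar u_x,\qquad
 \bar\rho\bar D\bar u=-\bar p_x,\qquad
 \bar D\bar\theta=-\tfrac23\bar\theta\bar u_x .
\end{equation}

\begin{assumption}\label{ass:euler}
The triple $(\bar\rho,\bar u,\bar\theta)\in C^2([0,T]\times\T)$ solves
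\eqref{euler}, with $\bar\rho,\bar\theta>0$ and $\int\bar\rho\,dx=1$.
\end{assumption}

We define
\[
 \bar M=\frac{\bar\rho}{(2\pi\bar\theta)^{3/2}}
 \exp\Big(-\frac{|v-\bar ue_1|^2}{2\bar\theta}\Big),\qquad
 \bar\sigma=\log\frac{\bar\rho}{(2\pi\bar\theta)^{3/2}}-\frac32 .
\]
Then $\int\bar M\log\bar M\,dv=\bar\rho\bar\sigma$ and $\bar D\bar\sigma=0$.

\subsection{Truncated solutions}

A \emph{regular solution} on $[t_0,t_1]$ is a continuous plane-symmetric function,
bounded by a Gaussian in $v$, which for $t>t_0$ is a smooth positive solution of
\eqref{landau} whose derivatives decay rapidly in $v$, locally uniformly in $t$.
Regular solutions are not known to be global. We therefore prove all estimates
for a larger class.

\begin{definition}\label{def:trunc}
A \emph{truncated solution with loss} $\delta\in[0,\frac12]$ is a regular
solution between finitely many times $t_k\in(0,T]$, at which
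$f(t_k)=f(t_k-)-g_k$. We require that $g_k\ge0$, that $f(t_k)\ge\vv^{-8}$ where
$g_k>0$, and that $\sum_k\int\vv g_k\,dv\,dx\le\delta$.
\end{definition}

For such a solution with $f_0$ as in Assumption~\ref{ass:data}, the total mass
$m(t)$ lies in $[1-\delta,1]$ and the energy does not increase. By convexity,
\begin{equation}\label{jump}
 (f\log f)(t_k)-(f\log f)(t_k-)\le-g_k\big(1+\log f(t_k)\big)\le8\vv g_k .
\end{equation}
The $H$-theorem and the usual bound on the negative part of $f\log f$ give
\begin{equation}\label{apriori}
 \sup_t\int f(\vv^2+|\log f|)\,dv\,dx+\sum_k\int\vv^2g_k\,dv\,dx
 +\frac1\eps\int_{t,x}D\lesssim1 .
\end{equation}
Constants never depend on $\eps$, on $\delta$ or on the number of jumps. They may
depend on $T$, on the Euler solution, and on an upper bound for the initial
energy and entropy.

\section{Relative entropy in the mass coordinate}\label{sec:rel}

Throughout this section Assumptions~\ref{ass:data} and~\ref{ass:euler} hold and
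$f$ is a truncated solution.

\begin{definition}
The \emph{relative entropy} and its density are
\[
 H(t)=H\big(f(t)\,|\,\bar M(t)\big)=\int\eta\,dx,\qquad
 \eta=\int\Big(f\log\frac f{\bar M}-f+\bar M\Big)dv .
\]
\end{definition}

We assume $H(0)\le2$. This bounds the initial energy and entropy in terms of the
Euler solution, and \eqref{apriori} gives $H(t)\lesssim1$. Young's inequality for
the convex function $(1+s)\log(1+s)-s$ yields, for every function $p\ge0$,
\begin{equation}\label{young}
 \int p\,|f-\bar M|\,dv\le\eta+\int p^2e^p\bar M\,dv .
\end{equation}
For a small constant $c$, take $p=\min(c,\sqrt\eta)\vv^2$ and then
$p=c\vv^2\one_{|v|>R}$. This gives, with some $c'>0$,
\begin{equation}\label{pinsker}
 \int\vv^2|f-\bar M|\,dv\lesssim\sqrt\eta+\eta,\qquad
 \int_{|v|>R}\vv^2f\,dv\lesssim\eta+e^{-c'R^2}.
\end{equation}

\begin{lemma}\label{lem:stress}
The stress $A=\int\big((v_1-\bar u)^2-\frac13|v-\bar ue_1|^2\big)f\,dv$ satisfies
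\[
 \int_0^t\!\int|A|\,dx\,ds\lesssim\int_0^tH\,ds+\eps^{1/4}.
\]
\end{lemma}

\begin{proof}
Since $A$ vanishes for $f=\bar M$, \eqref{pinsker} gives $|A|\lesssim\eta$
wherever $\eta$ exceeds a small fixed constant. Elsewhere $\rho$ is bounded above
and below, $\int\vv^2f\,dv\lesssim1$, and $(u-\bar u)^2\lesssim\eta$. By symmetry,
\[
 \iint\big(z_1^2-\tfrac13|z|^2\big)F
 =2\rho\big(A-\tfrac23\rho(u-\bar u)^2\big).
\]
For $|z|\le R$ we use \eqref{test} with $e=e_1$, $\varphi=z_1$ and
$\omega=|z|^2\one_{|z|\le R}$. For $|z|>R$ we use \eqref{pinsker}. The result is
$|A|\lesssim\eta+e^{-c'R^2/4}+R^{5/2}\sqrt D$. Take $R=\eps^{-1/10}$ and apply
\eqref{apriori}.
\end{proof}

We define the mass coordinates $y(t,x)$ and $\bar y(t,x)$, for $x\in\R$, by
\[
 y_x=\rho/m,\quad y_t=-\rho u/m,\qquad
 \bar y_x=\bar\rho,\quad\bar y_t=-\bar\rho\bar u .
\]
Both have mean zero on $[0,1]$ at $t=0$. The equation for $y_t$ holds between
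jumps, and $\int_0^1y\,dx$ is kept continuous across them. The jumps of $y$ thus
add up to $O(\delta)$ in the uniform norm. The difference $d=y-\bar y$ is
periodic.

\begin{lemma}\label{lem:d}
For every $\tau\in(0,1)$,
\[
 \|d(t)\|_\infty\le\tau\sqrt{H(t)}
 +C_\tau\Big(\sqrt{H(0)}+\int_0^t\sqrt H\,ds+\delta\Big).
\]
\end{lemma}

\begin{proof}
Integrating $d_t=\bar\rho\bar u-\rho u/m$ and using \eqref{pinsker}, we bound
$\|d(t)\|_1$ by a multiple of the bracket. For an interval $I$, \eqref{young} with
the constant $p=2\sqrt H/\tau$ gives
\[
 \int_I|\rho-\bar\rho|\,dx\le(\tau/2+C_\tau|I|)\sqrt H .
\]
Fix $|I|$ so small that $C_\tau|I|\le\tau/2$. The claim follows from
$\sup_I|d|\le|I|^{-1}\|d\|_1+\int_I|d_x|$ and $d_x=\rho/m-\bar\rho$.
\end{proof}

\begin{theorem}\label{thm:general}
Every truncated solution with $H(0)\le2$ satisfies
\[
 \sup_{t\le T}H(t)\lesssim H(0)+\eps^{1/4}+\delta+\int_{t,x}|J| .
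\]
\end{theorem}

\begin{proof}
We split $\bar\theta\eta=\bar\theta\kappa+E$, where
\[
 \kappa=h-\rho\bar\sigma,\qquad
 E=\int\Big(\tfrac12|v-\bar ue_1|^2-\tfrac52\bar\theta\Big)f\,dv+\bar p .
\]

\emph{The energy part.} The weight in $E$ is a collision invariant. By
\eqref{euler}, applying $\partial_t+v_1\partial_x$ to it gives
\[
 \bar\theta\bar\sigma_x(v_1-\bar u)-\bar u_x(v_1-\bar u)^2
 +\tfrac53\bar\theta\bar u_x .
\]
Moreover $\frac d{dt}\int\bar p\,dx=-\frac23\int\bar p\bar u_x\,dx$, and a jump
increases $\int E\,dx$ by at most $C\int g_k\,dv\,dx$. Hence
\begin{equation}\label{Epart}
 \Big[\int E\,dx\Big]_0^t\le\int_0^t\!\int
 \Big(\bar\theta\bar\sigma_x\rho(u-\bar u)-\tfrac23\bar u_xE-\bar u_xA\Big)
 +C\delta .
\end{equation}

\emph{The entropy part.} Define $C^2$ functions, $1$-periodic in the mass
coordinate, by $\Theta(t,\bar y)=\bar\theta$ and $S(\bar y)=\bar\sigma$. The
function $S$ does not depend on $t$ because $\bar D\bar\sigma=0$, and
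$\Theta_t(t,\bar y)=\bar D\bar\theta$. Between jumps,
\[
 h_t+(uh+J/\rho)_x=-D/\eps .
\]
We test this with $\Theta(t,y)>0$. The convective terms cancel because
$y_t+uy_x=0$, so
\[
 \frac d{dt}\int\Theta(t,y)h\,dx\le
 \int\big(\Theta_t(t,y)h+\Theta_y(t,y)J/m\big)dx .
\]
Also $\int\rho\,\Theta(t,y)S(y)\,dx=m\int_0^1\Theta(t,y')S(y')\,dy'$. By
\eqref{jump} and \eqref{apriori}, the jumps contribute at most $C\delta$. For
$\tilde\kappa=h-\rho S(y)$ we obtain
\begin{equation}\label{lagr}
 \Big[\int\Theta(\cdot,y)\tilde\kappa\,dx\Big]_0^t\le
 \int_0^t\!\int\Theta_t(\cdot,y)\tilde\kappa+C\int_{t,x}|J|+C\delta .
\end{equation}

We now return from $y$ to $\bar y$. The identity
$\kappa=\eta+\int(f-\bar M)(\log\bar M+1-\bar\sigma)\,dv$ shows that
$\|\kappa\|_1\lesssim\sqrt H$. Since $\bar\sigma_x=\bar\rho S'(\bar y)$,
\[
 \tilde\kappa=\kappa-\bar\sigma_xd+O\big(|\rho-\bar\rho||d|+\rho d^2\big).
\]
Thus, up to errors that are $O(\mathcal R)$ in $L^1(\T)$, where
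$\mathcal R=\|d\|_\infty(\sqrt H+\|d\|_\infty)$, we may replace
\[
 \Theta(t,y)\tilde\kappa\ \text{ by }\ \bar\theta(\kappa-\bar\sigma_xd),\qquad
 \Theta_t(t,y)\tilde\kappa\ \text{ by }\ (\bar D\bar\theta)(\kappa-\bar\sigma_xd).
\]
From $\partial_t\bar\sigma_x+(\bar u\bar\sigma_x)_x=0$ and
$\bar Dd=-\rho(u-\bar u)/m$ we get
\[
 \Big[\int\bar\theta\bar\sigma_xd\,dx\Big]_0^t=\int_0^t\!\int
 \bar\sigma_x\Big((\bar D\bar\theta)d-\bar\theta\rho(u-\bar u)\Big)+O(\delta).
\]
Adding this to \eqref{lagr} gives
\begin{multline}\label{Spart}
 \Big[\int\bar\theta\kappa\,dx\Big]_0^t\le-\int_0^t\!\int
 \Big(\tfrac23\bar u_x\bar\theta\kappa+\bar\theta\bar\sigma_x\rho(u-\bar u)\Big)\\
 +C\Big(\mathcal R(t)+\mathcal R(0)+\int_0^t\mathcal R\,ds
 +\int_{t,x}|J|+\delta\Big).
\end{multline}

In the sum of \eqref{Epart} and \eqref{Spart} the terms with $\bar\sigma_x$
cancel, and the remaining integrand is $-\bar u_x(\frac23\bar\theta\eta+A)$.
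Lemma~\ref{lem:d} gives
\[
 \mathcal R(t)\le C\tau H(t)+C_\tau\Big(H(0)+\int_0^tH\,ds+\delta\Big).
\]
We choose $\tau$ small enough to absorb the first term. Lemma~\ref{lem:stress}
and Gr\"onwall's inequality finish the proof.
\end{proof}

\section{Estimates}\label{sec:est}

It remains to show that $\int_{t,x}|J|$ is small. In the first two subsections
$f=f(v)$ is any positive Schwartz function, no symmetry is needed, and all
constants are absolute.

\subsection{Coercivity of the entropy production}

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball
$B_1$. Let $\mu$ be the probability measure proportional to $\chi^2f\,dv$, and
let $\bar v$ and $\Sigma$ be its mean and covariance matrix.

\begin{lemma}\label{lem:affine}
Suppose $\int f=1$ and $\int_{B_1}f\ge\frac12$. There are a matrix $\Omega$ and a
vector $b$, with $|\Omega|+|b|\lesssim|\Sigma^{-1}|$, such that
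\[
 \int\vv^{-3}|\xi-\Omega v-b|^2f\lesssim|\Sigma^{-1}|^2D .
\]
In particular, $\int\vv^{-3}|\nabla\sqrt f|^2\lesssim|\Sigma^{-1}|^2(1+D)$.
\end{lemma}

\begin{proof}
Put $q=z\wedge(\xi-\xi_*)$, so that $2D=\iint|z|^{-3}|q|^2F$. Then
$\iint\vv^{-3}|q|^2f(v)\,dv\,d\mu(w)\lesssim D$. For a unit vector $e$,
\[
 \int q\;(w-\bar v)\cdot e\,d\mu(w)=-(\Sigma e)\wedge\xi(v)+\ell_e(v).
\]
Here $\ell_e$ collects the terms with $\xi_*$. It is affine in $v$, and an
integration by parts in $w$ shows that its coefficients are bounded. The left
side has squared norm $O(D)$ in $L^2(\vv^{-3}f\,dv)$. Take $e$ parallel to
$\Sigma^{-1}e_k$, and use $2\xi=\sum_k(e_k\wedge\xi)\wedge e_k$.
\end{proof}

We call $f$ \emph{normalized} if $\int f=1$, $\int_{B_1}f=\frac12$, and no ball of
radius one has mass greater than $\frac12$. The next two lemmas are proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:cov}
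If $f$ is normalized, $K\ge2$ and $\int_{B_K}f\ge\frac34$, then
$|\Sigma^{-1}|\lesssim(1+KD)^3$.
\end{lemma}

\begin{lemma}\label{lem:max}
There is $c_0\in(0,\frac14]$ with the following property. Suppose $f$ is
normalized, $K\ge2$, and $KD+\int_{|v|>K}f\le c_0$. Then there is a Maxwellian
$M$, whose parameters lie in a fixed compact subset of
$(0,\infty)\times\R^3\times(0,\infty)$, such that $\psi=\sqrt f-\sqrt M$ satisfies
\[
 \int\vv^{-1}\psi^2+\|\vv^{-3}\psi^2\|_{L^3}\lesssim D .
\]
\end{lemma}

\subsection{The entropy flux}

\begin{theorem}\label{thm:flux}
For every positive Schwartz function $f$ and every $R\ge2$,
\[
 J^2\lesssim B\Big(R^3D+\iint_{|z|\ge R}F\log^2|z|\Big).
\]
\end{theorem}

\begin{proof}
Suppose first that $f$ is normalized. Let $K\ge2$ and
$\Lambda_K=\int_{|v|>K}f\log^2|v|$. We prove
\begin{align}
 \int f\log^2f&\lesssim\log^2K+\log^2(2+D)+\Lambda_K,\label{var}\\
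 J^2&\lesssim B\,(DK\log^2K+\Lambda_K).\label{Jnorm}
\end{align}
We use that, for $N\ge1$,
\begin{equation}\label{logs}
 1+\log^2f\lesssim\log^2(2N\vv)+N^{-1}\vv^{-3}f^{2/3}
 \qquad\text{where }f\ge\vv^{-12}.
\end{equation}

\begin{enumerate}[(i)]
\item Let $K_1\ge K$ be minimal with $\int_{B_{K_1}}f\ge\frac34$. Then
$\log^2K_1\le\log^2K+4\Lambda_K$. By Lemmas~\ref{lem:affine} and~\ref{lem:cov}
and the H\"older and Sobolev inequalities,
\[
 \int\vv^{-3}f^{5/3}\le\|\vv^{-3}f\|_{L^3}\lesssim N:=(1+K_1D)^7 .
\]
Multiply \eqref{logs} by $f$ and integrate. Where $f<\vv^{-12}$ we have
$f\log^2f\lesssim\vv^{-6}$. This proves \eqref{var}.

\item Suppose $KD+\int_{|v|>K}f>c_0$. Then
$\log^2K\lesssim DK\log^2K+\Lambda_K$. Hence \eqref{Jnorm} follows from
\eqref{var} and $J^2\le B\int f\log^2f$.

\item Otherwise take $M$ from Lemma~\ref{lem:max}, and put
$\Phi(s)=s(\log s-\lambda)$ with $\lambda=\int M\log M/\int M$. Since
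$\int\Phi(M)=0$ and $M$ is even about its mean,
\[
 J=\int(v_1-u)\big(\Phi(f)-\Phi(M)\big).
\]
Choose $C_1\ge1$ with $4M\le C_1\vv^{-12}$, and let $U=\{f>C_1\vv^{-12}\}$.

Outside $U$, the mean value theorem in the variable $\sqrt s$ gives
$|\Phi(f)-\Phi(M)|\lesssim\vv^{-4}|\psi|$. This region contributes
$O((1+|u|)\sqrt D)$. Moreover $1+u^2\lesssim B$, because
$B\ge\Sigma_{11}\gtrsim1$ and $B\ge(|u|-1)_+^2$.

On $U$ we have $f\le4\psi^2$ and $|\Phi(f)-\Phi(M)|\lesssim f(1+|\log f|)$. By
\eqref{logs} with $N=1$,
\[
 \int_Uf(1+\log^2f)\lesssim K\log^2K\int\vv^{-1}\psi^2+\Lambda_K
 +\|\vv^{-3}\psi^2\|_{L^3}.
\]
Lemma~\ref{lem:max} and the Cauchy--Schwarz inequality give \eqref{Jnorm}.
\end{enumerate}

A general $f$ can be written as $f(v)=\rho s^{-3}\hat f((v-c)/s)$ with $\hat f$
normalized, because the largest mass in a ball is a continuous function of the
radius. Then
\[
 J=\rho^2s\hat J,\qquad B=\rho^2s^2\hat B,\qquad D=\rho^2s^{-3}\hat D .
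\]
Write $\mathcal T=\iint_{|z|\ge R}F\log^2|z|$.

If $s\le R$, apply \eqref{Jnorm} with $Ks=\max(2R,1/s)$. Then
$s^3K\log^2K\lesssim R^3$. For $|v-c|>Ks$ and $|w-c|<s$ we have
$|z|\ge|v-c|/2\ge R$ and $|v-c|/s\le|v-c|^2\le|z|^4$. Since $B_s(c)$ has mass
$\rho/2$, this gives $\rho^2\hat\Lambda_K\lesssim\mathcal T$, as required.

If $s>R$, then \eqref{var} with $K=2$ gives
$J^2\lesssim B(D+\rho^2\log^2s+\rho^2\hat\Lambda_2)$. Normalization implies
$\iint_{|z|\ge s}F\ge\rho^2/2$, so $\rho^2\log^2s\le2\mathcal T$. For $|v-c|>2s$
and $|w-c|<s$ we have $|z|\ge s$ and $|v-c|/s\le|z|$. Hence
$\rho^2\hat\Lambda_2\lesssim\mathcal T$.
\end{proof}

\subsection{Large relative velocities}

Now $f$ is again a truncated solution. Let $k$ be the periodic function equal to
$\frac12-x$ on $(0,1)$, so that $k'$ is the Dirac comb minus one. For an odd
function $\Psi$ and a weight $\phi(v)$, consider
\[
 I(t)=\int_{\T^2}k(x-x')\iint\Psi(z_1)\phi\phi_*f(x,v)f(x',w)\,dx\,dx' .
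\]
Between jumps,
\begin{multline}\label{bony}
 \frac{dI}{dt}=\int_\T\iint z_1\Psi(z_1)\phi\phi_*F\,dx
 -\int_{\T^2}\iint z_1\Psi(z_1)\phi\phi_*f(x,v)f(x',w)\,dx\,dx'\\
 +\frac2\eps\int_{\T^2}k(x-x')\iint\Psi(z_1)\phi\phi_*Q(f)(x,v)f(x',w)\,dx\,dx' .
\end{multline}
For $\Psi(z_1)=z_1$ and $\phi=1$ the last term vanishes, and \eqref{apriori}
gives Bony's estimate
\begin{equation}\label{B}
 \int_{t,x}B\lesssim1 .
\end{equation}
Combining it with \eqref{test} for $e=e_1$, $\varphi=z_1$ and
$\omega=\one_{V\le|z|\le2V}$, we find
\begin{equation}\label{shell}
 \int_{t,x}\iint_{V\le|z|\le2V}F\lesssim V^{-2}+(\eps V)^{1/2}.
\end{equation}
The right side is smallest at the speed $Z=\eps^{-1/5}\ge2$. Beyond that speed it
grows, which reflects the weakness of Coulomb collisions. The next lemma
recovers decay.

\begin{lemma}\label{lem:tail}
The function $G(V)=\int_{t,x}\iint_{|z|\ge V}F$ satisfies
$G(\lambda Z)\lesssim Z^{-2}\lambda^{-1/10}$ for all $\lambda\ge1$.
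\end{lemma}

\begin{proof}
Let $X=1+\sup_{\lambda\ge1}Z^2\lambda^{1/10}G(\lambda Z)$. This is finite by the
Gaussian bound, and we show that $X\lesssim X^{1/2}$. Fix $V=\lambda Z$ with
$\lambda\ge1$. By \eqref{shell},
\begin{equation}\label{G4}
 G(V/4)\lesssim XZ^{-2}\lambda^{-1/10}.
\end{equation}
Write $r=|v_\perp|$, and let $\vartheta$ be the angle between $v_\perp$ and
$w_\perp$. By plane symmetry, $\vartheta$ is uniformly distributed under $F$ given
$(v_1,r,w_1,r_*)$.

\begin{enumerate}[(i)]
\item \emph{Interaction within a ring.} Set
\[
 W=\iint_{V\le r,r_*<2V}\min(z_1^2,Z^2)F .
\]
We use \eqref{bony} with $\Psi(z_1)=Z\arctan(z_1/Z)$ and $\phi=\phi_0(r/V)$, where
$\phi_0$ is smooth and $\one_{[1,2]}\le\phi_0\le\one_{[1/2,4]}$. The first term
on the right of \eqref{bony} dominates a multiple of $\int W\,dx$. By
\eqref{apriori},
\[
 \int\phi f\,dv\,dx+\sum_k\int\phi g_k\,dv\,dx\lesssim V^{-2},\qquad
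 \int|v|\phi f\,dv\,dx\lesssim V^{-1}.
\]
So $I$, the sum of its jumps, and the second term are all $O(ZV^{-3})$.

For the last term we apply \eqref{weakQ} to $\zeta(v)=\Psi(v_1-c)\phi(v)$.
Uniformly in $c\in\R$ we have $|\nabla\zeta|\lesssim1$ and
$|D^2\zeta|\lesssim1/Z$. Therefore
\[
 |z|^{-1}|\nabla\zeta-\nabla\zeta_*|^2\lesssim\min\big(|z|Z^{-2},|z|^{-1}\big)
 \le Z^{-1/4}|z|^{-3/4},
\]
and the left side vanishes unless $r+r_*\ge V/2$. On that set
$|z|\ge\frac V2|\sin(\vartheta/2)|$. Thus the average of $|z|^{-3/4}$ over
$\vartheta$ is $O(V^{-3/4})$, and $|z|\ge V/4$ for at least half of the angles.
It follows that
\[
 \Big|\int Q(f)\zeta\,dv\Big|^2\lesssim
 D\,Z^{-1/4}V^{-3/4}\iint_{|z|\ge V/4}F .
\]
Using $\int_{t,x}D\lesssim\eps=Z^{-5}$ and \eqref{G4}, we conclude that
\begin{equation}\label{W}
 \int_{t,x}W\lesssim ZV^{-3}
 +V^{-2}\big(\eps^{-1}Z^{-1/4}V^{-3/4}G(V/4)\big)^{1/2}
 \lesssim X^{1/2}Z^{-1}\lambda^{-12/5}.
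\end{equation}

\item \emph{Interaction of the ring with slower particles.} Fix $(t,x)$. Consider
the restrictions of $f\,dv$ to $\{V\le r<2V\}$ and to $\{r<2V\}$. Let $n$ and $n'$
be their masses, put $P_V=nn'$, and let $\ell=Z\lambda^{-11/20}\le Z$.

\begin{enumerate}[(a)]
\item Suppose neither measure has half of its mass in a slab
$\{|v_1-c|\le\ell\}$. Then $W\ge\ell^2n^2/2$ and $B\ge\ell^2n'^2/2$, so
$P_V\le2\ell^{-2}(BW)^{1/2}$.

\item Suppose one of them has. Take $v$ from that measure and $w$ from the other.
The pairs with $|v_1-c|\le\ell$ and $\cos\vartheta\le0$ have mass at least
$P_V/4$, and they satisfy $V\le|z_\perp|\le4V$. Those with $|z_1|>V$ have mass at
most $B/V^2$. The others satisfy $V\le|z|\le5V$ and $|\Pi e_1|^2\ge\frac12$.

Apply \eqref{test} with $e=e_1$, $\omega=\one_{V\le|z|\le5V}$ and
$\varphi=\ell\arctan((v_1-c)/\ell)$. The term $\Pi e_1\cdot\nabla_v\varphi$ is
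nonnegative everywhere, and it is at least $\frac14$ on these remaining pairs.
Hence
\[
 P_V\lesssim V^{-2}B+\ell\big(V^{-2}B^{1/2}+(VD)^{1/2}\big)
 \Big(\iint_{|z|\ge V}F\Big)^{1/2}.
\]
\end{enumerate}
We integrate both bounds, using \eqref{B}, \eqref{G4}, \eqref{W} and
$V^{-2}\le(\eps V)^{1/2}$:
\[
 \int_{t,x}P_V\lesssim V^{-2}+\ell\big(\eps VG(V)\big)^{1/2}
 +\ell^{-2}\Big(\int_{t,x}W\Big)^{1/2}
 \lesssim X^{1/2}Z^{-2}\lambda^{-1/10}.
\]

\item \emph{Summation.} If $|z|\ge8V$, then $|z_1|\ge V$ or $\max(r,r_*)\ge V$.
Therefore
\[
 G(8V)\le V^{-2}\int_{t,x}B+2\sum_{j\ge0}\int_{t,x}P_{2^jV}
 \lesssim X^{1/2}Z^{-2}\lambda^{-1/10}.
\]
By \eqref{shell}, $G(Z)-G(8Z)\lesssim Z^{-2}$. Thus $X\lesssim X^{1/2}$.
\qedhere
\end{enumerate}
\end{proof}

\begin{corollary}\label{cor:reg}
Let Assumptions~\ref{ass:data} and~\ref{ass:euler} hold. Every truncated solution
with loss $\delta$ and $H(0)\le2$ satisfies
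\[
 \sup_{t\le T}H(t)\le C\big(H(0)+\eps^{1/5}|\log\eps|+\delta\big),
\]
where $C$ depends only on $T$ and the Euler solution. In particular,
\eqref{main} holds for regular solutions with $H(0)\le2$.
\end{corollary}

\begin{proof}
Summing Lemma~\ref{lem:tail} over dyadic $\lambda$ gives
$\int_{t,x}\iint_{|z|\ge Z}F\log^2|z|\lesssim Z^{-2}\log^2Z$. By
Theorem~\ref{thm:flux} with $R=Z$, and by \eqref{apriori} and \eqref{B},
\[
 \int_{t,x}|J|\lesssim\big(Z^3\eps+Z^{-2}\log^2Z\big)^{1/2}
 \lesssim\eps^{1/5}|\log\eps| .
\]
Now apply Theorem~\ref{thm:general}.
\end{proof}

\section{Global renormalized solutions}\label{sec:global}

Following \cite{Lio,Vil}, we use this notion of solution.

\begin{definition}
A \emph{renormalized solution with defect measure} is a function $f\ge0$ with
constant mass and bounded energy and entropy, such that
$\sqrt{f(t,x,\cdot)}\in H^1_{\rm loc}$ for almost every $(t,x)$ and the following
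holds. For every $\beta(s)=s/(1+\alpha s)$ with $\alpha>0$,
\begin{multline}\label{renorm}
 \eps(\partial_t+v_1\partial_x)\beta(f)\ge D_v^2:\big(a\beta(f)\big)
 -2\operatorname{div}_v\big(\beta(f)\operatorname{div}_va\big)\\
 +8\pi f\big(f\beta'(f)-\beta(f)\big)-\beta''(f)\,a\nabla_vf\cdot\nabla_vf
\end{multline}
in the sense of distributions, with initial value $\beta(f_0)$.
\end{definition}

Regular solutions satisfy \eqref{renorm} with equality. Our main result is the
following.

\begin{theorem}\label{thm:global}
For every $\eps\in(0,1/32]$ and every $f_0$ satisfying
Assumption~\ref{ass:data}, there is a global plane-symmetric renormalized
solution $f$ of \eqref{landau} with defect measure that has the following
property. For every Euler solution satisfying Assumption~\ref{ass:euler} and
$H(f_0|\bar M(0))\le1$, the estimate \eqref{main} holds for almost every
$t\in[0,T]$. The constant $C$ depends only on $T$ and the Euler solution.
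\end{theorem}

We need two known results.

\begin{enumerate}[(A)]
\item \emph{Local existence and continuation} \cite[Theorems 1.1, 1.3--1.5]{HST}.
Let the initial datum be positive and plane-symmetric, and suppose that it lies
in $H^4(\T\times\R^3)$ after multiplication by $e^{c\vv^2}$ for some $c>0$. Then
there is a regular solution. It stays in this class, with a possibly smaller $c$,
and it can be continued as long as $\|\vv^8f(t)\|_\infty$ is bounded.

(The criterion in \cite{HST} requires bounds on $f$ and on one velocity moment of
order greater than $9/2$, and this norm controls both. Periodicity and symmetry
are preserved by uniqueness.)

\item \emph{Velocity averaging} \cite{PS}. Let $w_n$ be bounded in $L^\infty$, and
let $(\partial_t+v_1\partial_x)w_n$ be a sum of $v$-derivatives of order at most
two of locally uniformly bounded measures. Then $\int w_n\varphi\,dv$ is
relatively compact in $L^1_{\rm loc}$ for every $\varphi\in C_c^\infty(\R^3)$.
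\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
\emph{Approximation.} By truncating, mollifying and adding a small Gaussian, we
find data $f_0^n$ of mass one, as in (A), that converge to $f_0$ in $L^1(\vv^2)$
together with their entropies. Choose $L_n\to\infty$ with
$\vv^8f_0^n\le L_n$.

For a regular solution let $N(t)=\|\vv^8f(t)\|_\infty$. Then $|a|\lesssim N$. At a
maximum point of $\vv^8f$ we have $f_x=0$ and $D_v^2f\le ND_v^2\vv^{-8}$. Hence
$N'\le CN^2/\eps$. By (A), a solution with $N\le2L_n$ initially exists for a time
$c\eps/L_n$, where $c>0$ is absolute.

Fix a smooth nondecreasing $\gamma$ with $\gamma(s)=s$ on $[0,1]$ and
$\gamma(s)\le\min(s,2)$. At each time $t_k=kc\eps/L_n$, $k\ge1$, we replace $f$ by
\[
 L_n\vv^{-8}\gamma\big(\vv^8f/L_n\big)
\]
and restart. This changes $f$ only on a compact set, so (A) applies again. We
obtain a global function $f^n$.

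Where $g_k>0$ we have $f^n(t_k)\ge L_n\vv^{-8}$. The functional
$\int f^n(\log f^n+|v|^2)\,dv\,dx$ is bounded below and does not increase between
jumps. By the first inequality in \eqref{jump}, at time $t_k$ it drops by at
least
\[
 \int g_k\big(\log L_n-8\log\vv+|v|^2\big)\,dv\,dx
 \ge\frac12\int g_k\big(\log L_n+|v|^2\big)\,dv\,dx
\]
for large $n$. Hence $f^n$ is a truncated solution on every $[0,T]$, with loss
$\delta_n\lesssim(\log L_n)^{-1/2}\to0$.

\emph{Compactness.} We follow the strategy of \cite{Lio,Vil}, with $\eps$ fixed.
By \eqref{apriori} a subsequence converges weakly in $L^1$, on bounded time
intervals, to some $f$. Each $f^n$ satisfies \eqref{renorm} with equality, up to a
measure of mass at most $\delta_n$ coming from the jumps. The coefficients $a^n$
and $\operatorname{div}_va^n$ are bounded in $L^1_{\rm loc}$. The last term of
\eqref{renorm} is nonnegative, so testing with a cutoff in $v$ bounds it in
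$L^1_{\rm loc}$ as well.

Thus (B) applies to $\beta(f^n)$. By equi-integrability, $\beta(f^n)-f^n\to0$ in
$L^1$ as $\alpha\to0$, uniformly in $n$. Together with the energy bound this
gives, along a subsequence and for almost every $(t,x)$, that
$f^n(t,x,\cdot)\to f(t,x,\cdot)$ narrowly.

Fix such a point, and write $D_n$ for the entropy production of $f^n$ there. If
$\rho(t,x)=0$, then $f^n\to0$ in $L^1_v$. If $\rho(t,x)>0$, rescale so that $B_1$
contains more than half of the mass of $f(t,x,\cdot)$. The matrices $\Sigma_n$
converge to the covariance of an absolutely continuous measure, which is
invertible. By Lemma~\ref{lem:affine}, along every subsequence on which $D_n$ is
bounded,
\begin{equation}\label{ptconv}
 \sqrt{f^n}\rightharpoonup\sqrt f\ \text{ in }H^1_{\rm loc},\qquad
 f^n\to f\ \text{ in }L^1\cap L^2_{\rm loc}.
\end{equation}
Such subsequences exist almost everywhere, by Fatou's lemma.

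It follows that $\one_{D_n\le L}\|f^n-f\|_{L^1_v}\to0$ almost everywhere, for each
$L$. The set $\{D_n>L\}\subset[0,T]\times\T$ has measure $O(1/L)$. So
$\|f^n-f\|_{L^1_v}\to0$ in measure, and by equi-integrability $f^n\to f$ strongly
in $L^1$.

\emph{Passage to the limit.} Strong convergence handles every term of
\eqref{renorm} except the last. For a test function $\varphi\ge0$ put
\[
 q_n(t,x)=\int\varphi\,\big(-4f^n\beta''(f^n)\big)\,
 a^n\nabla\sqrt{f^n}\cdot\nabla\sqrt{f^n}\,dv,
\]
and define $q$ in the same way from $f$. Under \eqref{ptconv}, $a^n\to a$ locally
uniformly in $v$. The function $s\beta''(s)$ is bounded and continuous. Weak lower
semicontinuity therefore gives $q\le\liminf(q_n+\tau D_n)$ almost everywhere, for
each $\tau>0$. Fatou's lemma and $\tau\to0$ yield
$\int_{t,x}q\le\liminf\int_{t,x}q_n$, which proves \eqref{renorm}. Mass is
conserved because $\delta_n\to0$.

The solution $f$ was constructed without reference to any Euler flow. Given one,
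we have $H(f_0^n|\bar M(0))\to H(f_0|\bar M(0))$. Along a subsequence,
$f^n(t)\to f(t)$ almost everywhere for almost every $t$. Corollary~\ref{cor:reg}
and Fatou's lemma give \eqref{main}.
\end{proof}

\begin{corollary}
Let $f^\eps$ be the solutions of Theorem~\ref{thm:global} with data $f_0^\eps$. If
$H(f_0^\eps|\bar M(0))\to0$ as $\eps\to0$, then
\[
 \operatorname*{ess\,sup}_{t\le T}\int\vv^2|f^\eps-\bar M|\,dv\,dx\to0 .
\]
In particular, the densities of mass, momentum and energy converge to those of
the Euler flow in $L^\infty(0,T;L^1(\T))$.
\end{corollary}

\begin{proof}
Combine \eqref{main} with \eqref{pinsker}.
\end{proof}

\section{Conclusions}\label{sec:conc}

For plane-symmetric flows, the compressible Euler limit of the Landau--Coulomb
equation needs only the convergence of the initial relative entropy. It holds
with an algebraic rate for as long as the Euler solution is of class $C^2$.

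Several questions remain open. The mass coordinate and Bony's estimate are
one-dimensional, and Lemma~\ref{lem:tail} also uses rotational symmetry in
$v_\perp$. Only Theorem~\ref{thm:flux} and the lemmas behind it are free of these
restrictions. We have not shown that \eqref{main} holds for \emph{every}
renormalized solution, and we do not treat shocks or a self-consistent electric
field. Finally, we do not claim that the exponent $1/5$ is optimal. For smooth
data, the perturbative results \cite{DYY2,LLXZ} give better rates.

\appendix

\section{Proofs of Lemmas~\ref{lem:cov} and~\ref{lem:max}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Apply \eqref{test} with $e=e_k$, $\omega=\one_{1\le|z|\le2K}$ and
$\varphi=\chi^2(v)(v-\bar v)_k$, and sum over $k$. The main term is
$2\iint\omega\chi^2F$, because $\tr\Pi=2$. The other terms in the bracket are
$O(\chi|v-\bar v|)$. Hence
\[
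 \iint\omega\chi^2F\lesssim(\tr\Sigma)^{1/2}(1+KD)^{1/2}.
\]
For each $v\in B_1$, the set $B_K\setminus B_1(v)$ has mass at least $\frac14$. So
the left side is at least $\frac18$, and $\tr\Sigma\gtrsim(1+KD)^{-1}$.

Next take any unit vector $e$, with $\omega=|z|^2\one_{|z|\le4}$ and
$\varphi=(z\cdot e)\chi^2\chi_*^2$. The integrand on the left of \eqref{test} is
\[
 \Big(2|z|^2\chi^2\chi_*^2+O\big(|z\cdot e|\chi\chi_*\big)\Big)F .
\]
This gives $\tr\Sigma\lesssim(e\cdot\Sigma e)^{1/2}(1+D)^{1/2}$. Therefore
$e\cdot\Sigma e\gtrsim(1+KD)^{-3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
By Lemma~\ref{lem:cov}, $|\Sigma^{-1}|\lesssim1$. Take $\Omega$ and $b$ from
Lemma~\ref{lem:affine}. Substituting the affine approximation of $\xi$ into
$q=z\wedge(\xi-\xi_*)$ gives
\[
 \iint|z\wedge\Omega z|^2\,d\mu\,d\mu\lesssim D .
\]
By Lemma~\ref{lem:affine} and Sobolev's inequality, the density of $\mu$ lies in a
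fixed ball of $L^3(B_2)$. For a traceless matrix $\Omega'\ne0$, the polynomial
$z\wedge\Omega'z$ vanishes only on a null set. By weak compactness, the left side
therefore dominates a fixed multiple of the squared norm of the traceless part
of $\Omega$. So there is a bounded $\nu\in\R$ with $|\Omega+\nu I|^2\lesssim D$.

Put $\Gamma=\exp(-\nu|v|^2/2+b\cdot v)$ and $g=\sqrt{f/\Gamma}$. Then
\begin{equation}\label{dir}
 \int\vv^{-3}|\nabla g|^2\Gamma
 =\frac14\int\vv^{-3}|\xi+\nu v-b|^2f\lesssim D .
\end{equation}
For $L\ge1$, Poincar\'e's inequality gives a constant $c_L\ge0$ with
\begin{equation}\label{poinc}
 \|\sqrt f-c_L\sqrt\Gamma\|_{L^2(B_L)}\le C_L\sqrt D .
\end{equation}
If $C_L\sqrt D\le\frac14$, then $\int_{B_L}f\le1$ and $\int_{B_1}f=\frac12$ imply
that $c_L$ is bounded above and below and that
\[
 \int_{B_L}\Gamma\le8\int_{B_1}\Gamma\lesssim1 .
\]
On the other hand, $\nu\le L^{-2}$ would give
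$\int_{B_L}\Gamma\ge e^{-1/2}|B_L|$. Fixing $L$ large and then $c_0$ small, we
conclude that $\nu\gtrsim1$.

We finish with a weighted Poincar\'e inequality of the type used in \cite{DL}.
Outside a fixed ball $B_{L'}$,
\[
 \operatorname{div}\big(v\vv^{-3}\Gamma\big)\le-\tfrac\nu2\vv^{-1}\Gamma .
\]
Let $M=c_{L'}^2\Gamma$, so that $\psi=(g-c_{L'})\sqrt\Gamma$. Integrating the
divergence against $(g-c_{L'})^2$ gives
\[
 \int\vv^{-1}\psi^2\lesssim\int_{B_{L'}}\psi^2
 +\Big(\int\vv^{-1}\psi^2\Big)^{1/2}
 \Big(\int\vv^{-3}|\nabla g|^2\Gamma\Big)^{1/2}.
\]
By \eqref{dir} and \eqref{poinc}, $\int\vv^{-1}\psi^2\lesssim D$. After decreasing
$c_0$, the constant $c_{L'}$ is bounded above and below. Finally,
$|\nabla\psi|\lesssim\sqrt\Gamma\,|\nabla g|+\vv|\psi|$, and Sobolev's inequality
for $\vv^{-3/2}\psi$ gives the $L^3$ bound.
\end{proof}

\end{document}
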